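\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tG}{\widetilde G}
\newcommand{\Circ}{\mathrm{Circ}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\im}{\mathrm{Im}}
\newcommand{\dd}{\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{The scaling limit of the domain walls of the planar voter model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
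\maketitle

\begin{abstract}
We consider the nearest-neighbour voter model on $\Z^2$, started from independent fair opinions, and the lattice curves which separate the two opinions at time $t$. We prove that these curves, rescaled by $\sqrt t$, converge to the zero level lines of the Gaussian field which describes the density fluctuations. In particular they are locally $\SLE_4$ curves, of dimension $3/2$. No coarse-graining is applied to the configuration. We first show that the critical window for percolation of opinions at scale $\sqrt t$ has width of exact order $(\log t)^{-1/2}$. We then show that the field has a deterministic height gap across the walls, although the voter model at a fixed time offers neither a height function nor a spatial Markov property to work with.
\end{abstract}

\tableofcontents

\section{Introduction}

The voter model \cite{CS73,HL75} is the basic model of neutral competition between two types in space. In the plane it clusters, but only just. The probability that two neighbours disagree at time $t$ is of order $1/\log t$, and local densities fluctuate on all the scales $t^\alpha$, $0<\alpha<1/2$ \cite{CG86}. Duality with coalescing random walks gives a complete account of these densities. It says little about connectivity, and the geometry of the curves separating the two types has been studied mainly by simulation.

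Holmes, Mohylevskyy \& Newman \cite{HMN15} raised the question of the scaling limit and the dimension of voter interfaces. They considered the stationary model in a box with frozen boundary opinions, and measured a dimension close to $3/2$. Godr\`eche \& Picco \cite{GP24} found that this interface locally has the dimension of $\SLE_4$, but that it straightens out on the scale of the box. For the model started from independent opinions, Tartaglia, Cugliandolo \& Picco \cite{TCP15,TCP18} compared the domains with those of critical percolation. We know of no published convergence theorem for any of these curves.

We solve the problem for the model started from independent opinions. Its domain walls converge to level lines of a Gaussian free field (GFF), in the sense of Schramm \& Sheffield \cite{SS13}. The closest earlier results are the convergence of the contour lines of the discrete GFF \cite{SS09} and of Ginzburg--Landau fields \cite{Mil10}. Both concern Gibbs measures, and both use the spatial Markov property of the discrete model. Here the measure is out of equilibrium, the spins are $\pm1$, and the Gaussian approximation fails on all but a vanishing fraction of the scales between $1$ and $\sqrt t$.

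\subsection{The voter model and its domain walls}

Each site $x\in\Z^2$ has an opinion $\xi_t(x)\in\{-1,+1\}$. At rate one it adopts the opinion of a uniformly chosen neighbour. Under $\P_m$ the initial opinions are independent with mean $m$.

To resolve diagonal contacts we use the usual self-dual convention. Colour $(\Z+\frac12)^2$ like a chessboard. In the unit square centred at a site, draw the diagonal joining the black corners if the opinion is $+$, and the one joining the white corners if it is $-$. This gives a bond percolation on a rotated square lattice, together with its dual. We speak of $+$ \emph{paths} and $-$ \emph{paths}. The \emph{walls} are the disjoint simple curves which separate $+$ clusters from $-$ clusters, oriented with $+$ on their left. They cut the plane into $+$ and $-$ \emph{regions}.

We call $A(x,r)=\{y:r/4\le|y-x|\le r/2\}$ a \emph{ring}. The event $\Circ^\pm(x,r)$ is that this ring contains a $\pm$ circuit around $x$.

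\subsection{The fluctuation field and its level arcs}\label{ss:arcs}

Let $q_s(x)=(\pi s)^{-1}e^{-|x|^2/s}$, let $W$ be a space-time white noise, and set
\[
\Phi^r=\sqrt\pi\int_0^{r^2}q_s*W(\dd s),\qquad \Phi=\Phi^1 .
\]
The covariance of $\Phi$ is $\log(1/|x-y|)$ plus a smooth function. We normalise the GFF in the same way, put $\lambda=\pi/2$, and write $\phi^B$ for a GFF in $B$ with zero boundary values. Up to independent smooth functions, $\Phi^r$ and $\phi^B$ are both whole-plane GFFs, and smooth functions of compact support are Cameron--Martin directions for both. Their laws are therefore equivalent on compact subsets of $B$.

Let $D$ be a disc, with leftmost point $\mathsf a$ and rightmost point $\mathsf b$. Let $\phi$ be a GFF in $D$ with boundary values $M\ge\lambda$ on the upper arc and $-M$ on the lower arc. It can be coupled with an $\SLE_4(\varrho;\varrho)$ from $\mathsf a$ to $\mathsf b$, where $\varrho=M/\lambda-1$, in the following way. Given any initial segment of the curve, $\phi$ is a GFF in its complement with boundary values $+\lambda$ to the left and $-\lambda$ to the right of the segment. In any such coupling the curve is the same measurable function $\Gamma(\phi)$ of the field, called its \emph{zero level line} \cite{SS13,MS16,WW17}. Throughout, $M$ is a large constant, fixed in Section~\ref{s:chordal}.

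Fix a countable set $\mathcal F_+$ of nonnegative functions in $C_c^\infty(D)$ with the following property. Whenever $K$ is compact, $O\subset D$ is an open set containing $K$ and $C>0$, some $f\in\mathcal F_+$ is supported in $O$ and exceeds $C$ on $K$. Let $\mathcal F$ be the set of differences of elements of $\mathcal F_+$.

\begin{definition}
Let $U$ be a disc and $D$ a larger concentric disc. Extend $\Phi|_U$ to a field $\widehat\Phi$ on $D$ by sampling from the conditional law of $\phi$ given $\phi|_U$, so that the laws of $\widehat\Phi$ and $\phi$ are equivalent. A \emph{level arc} of $\Phi$ in $U$ is a sub-arc of $\Gamma(\widehat\Phi+f)$ lying in $U\setminus\mathrm{supp}f$, for some $f\in\mathcal F$.
\end{definition}

The function $f$ only serves to steer the chordal level line onto the arc. Every level arc is a simple curve of Hausdorff dimension $3/2$ \cite{Bef08}.

\subsection{Convergence of the rescaled walls}

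Our first result identifies the bias to which connectivity responds.

\begin{theorem}[Critical window]\label{th:window}
For every $\eta>0$ there is $a<\infty$ such that
\[
\liminf_{t\to\infty}\ \inf_x\ \P_{a/\sqrt{\log t}}\big[\xi_t\in\Circ^+(x,\sqrt t)\big]\ge1-\eta .
\]
On the other hand, $\liminf_{t\to\infty}\P_{a/\sqrt{\log t}}[\xi_t\in\Circ^-(0,\sqrt t)]>0$ for every $a$.
\end{theorem}

Rescale space by $\sqrt t$, and call any compact sub-arc of a rescaled wall a \emph{wall arc}. The distance between two oriented curves is the uniform distance, minimised over parametrisations. Our main result is as follows.

\begin{theorem}[Domain walls]\label{th:main}
Under $\P_0$, the configurations $\xi_t$ can be coupled with $\Phi$ so that $(\frac12\log t)^{1/2}\,\xi_t(\sqrt t\,\cdot)\to\Phi$ in probability, as distributions, and so that the following holds. For every disc $U$, compact $K\subset U$ and $\delta>0$, with probability tending to one as $t\to\infty$:

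$(i)$ every level arc in $K$ is within distance $\delta$ of a wall arc;

$(ii)$ every wall arc in $K$ of diameter at least $\delta$ is within distance $\delta$ of a level arc.
\end{theorem}

Thus the macroscopic walls are asymptotically determined by the Gaussian density fluctuations, and they are not those of critical percolation. The theorem also shows that, up to closure, the family of level arcs does not depend on the auxiliary choices in its definition.

\begin{remark}
We do not treat the frozen boundary conditions of \cite{HMN15,GP24}. In the units of $\Phi$ these are boundary values of order $\sqrt{\log t}$, which is consistent with the straightening observed there. The dimension $3/2$ is that of the limiting curves; we make no claim about the number of lattice steps in a wall.
\end{remark}

\subsection{Structure of the paper}

Section~\ref{s:heur} explains the scaling and the strategy. Section~\ref{s:tools} collects our tools. In Section~\ref{s:window} we prove the first part of Theorem~\ref{th:window}. In Section~\ref{s:local} we write the configuration as a local function of $\Phi$, which gives the second part, and we show that walls rarely come close to each other. Section~\ref{s:chordal} treats one chordal interface, and Section~\ref{s:final} deduces Theorem~\ref{th:main}. The estimates on the voter dynamics are proved in Appendices~\ref{app:gauss} and~\ref{app:dual}.

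\section{Heuristics}\label{s:heur}

Put $n=\log\sqrt t$ and $\theta=n^{-1/2}$. Where the local mean opinion is $u$, sites flip at rate about $\pi(1-u^2)/(4n)$. The density therefore solves a heat equation driven by a noise of size $\theta\sqrt{\pi(1-u^2)}$, and at scale $\sqrt t$ it is close to $\theta\Phi$. A wall, however, is a lattice object. A priori it might ignore biases of order $\theta$ altogether.

To exclude this, suppose we know that a bias $A\theta$ produces crossings. Replace the $J=A^{1.1}$ largest dyadic scales by a Gaussian field, and treat the smaller scales through coalescing walks. The Gaussian field can reach height $A$ on a small box at a cost $e^{O(A)}$. A wall visits that box with probability at most $e^{-cJ/\log J}$, which is much smaller. This gives a sharp threshold, whose width for the voter model is the error in the Gaussian approximation. That error is much less than $A$, and we iterate.

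Once the window has order $\theta$, the field has bounded boundary values along a wall. These values converge along a Brownian path which runs into the wall. At any small scale, a modification of bounded cost grafts onto the wall a new piece, built from fresh randomness, and leads the Brownian path onto it. The two facts are compatible only if the boundary value is deterministic. This height gap identifies the limit.

\section{Preliminaries}\label{s:tools}

Constants $c,C>0$ may change from line to line.

\subsection{Results from the literature}

\emph{Duality.} We have $\xi_t(x)=\xi_0(Y^x_t)$, where the $Y^x$ are coalescing rate one simple random walks \cite{Lig85}. We write $P_s$ and $p_s$ for their semigroup and kernel. For $s\ge2$, a given site is occupied by some walk at time $s$ with probability at most $C\log s/s$ \cite{BG80}. The probability that $k$ given sites are all occupied is at most the $k$th power of this \cite{BK02}. We refer to these as the \emph{density bounds}.

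\emph{RSW.} For a positively associated bond percolation with the symmetries of the square lattice, the probability of crossing a rectangle the long way is at least a function of the probability of crossing it the short way. This function is an increasing homeomorphism of $[0,1]$ which depends only on the aspect ratio \cite[Theorem 1]{KT23}. The law of $\xi_t$ under $\P_m$ is positively associated \cite[Theorem II.2.14]{Lig85}, and so is a Gaussian field with nonnegative covariances \cite{Pit82}.

\emph{Peierls.} There is $\eta_0>0$ with the following property. Suppose that events indexed by $(\ell/10)\Z^2$ have probability at least $1-\eta_0$ and range of dependence $10\ell$. Then, except with probability $e^{-n}$, every path of diameter $n\ell$ starting within $\ell$ of a given point passes within $\ell/4$ of a point whose event occurs.

\emph{OSSS.} Let $F$ be an indicator function of independent variables, determined by a randomised algorithm which reveals variable $i$ with probability $\delta_i$. Let $\mathrm{Inf}_i$ be the probability that resampling variable $i$ changes $F$. Then $\mathrm{Var}F\le\sum_i\delta_i\,\mathrm{Inf}_i$ \cite{OSSS05}.

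\emph{Gaussian shifts.} Let $H$ be a bounded increasing function of a Gaussian field $\phi$. Let $f\ge0$ be a Cameron--Martin direction of norm $\nu$, with standard normal coordinate $\zeta_f$. Write $\partial_f\E H=\frac{\dd}{\dd s}\E H(\phi+sf)|_{s=0}$. Then
\begin{equation}\label{shift}
\E\big[H(\phi+f)-H(\phi);\,|\zeta_f|\le z\big]\le e^{\nu z+\nu^2/2}\,\partial_f\E H .
\end{equation}
Indeed, after conditioning on the other coordinates it suffices to take $H=\mathbf 1_{\{\zeta_f\ge\tau\}}$ and to compare Gaussian densities on $[\tau-\nu,\tau]$.

\subsection{Two approximations of the voter model}

Let $L\to\infty$, $n=\log L+O(1)$ and $\theta=n^{-1/2}$. The \emph{window} is a disc whose radius is a fixed multiple of $L$. Define
\[
U(s,S,x)=P_S\xi_{L^2-s}(x),\qquad u(s,x)=U(s,s,x),\qquad s_j=4^{-j}L^2,
\]
\[
u_j=u(s_j,\cdot),\qquad G_j=\sqrt\pi\int_{s_j}^{L^2}q_s*W(\dd s).
\]

\begin{proposition}\label{p:gauss}
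The following hold under $\P_m$, uniformly in $m$.

$(a)$ Let $L^2e^{-n^{0.56}}\le s\le s'\le L^2$, $sn^{-21}\le S\le s$, $|x-y|\le n^{10}\sqrt{s'}$ and $1\le z\le n^{0.4}$. Then
\[
\P_m\Big[|U(s,S,y)-u(s',x)|>z\theta\sqrt{\log(ns'/s)}\Big]\le Ce^{-cz^2}.
\]
If $s'=L^2$, one may replace $u(s',x)$ by $m$.

$(b)$ Fix $\kappa>0$ and let $1\le J\le Cn^{0.55}$. There is a coupling with $W$ such that, with probability $1-o(1)$,
\[
|\arcsin u_j(x)-\arcsin m-\theta G_j(x)|\le\theta Jn^{-0.09}
\]
for all $j\in\{1,\dots,\lfloor J\rfloor,J\}$ and all $x$ in the window such that $|u_i(x)|\le1-\kappa$ for every integer $i<j$. The coupling uses the voter model only up to time $L^2-s_J$.
\end{proposition}

\begin{proposition}\label{p:dual}
Let $\zeta$ be any configuration, and let $\xi$ be the voter model run from $\zeta$ for time $T+T'$.

$(a)$ Let $L\le T\le L^3$ and $1\le T'\le Tn^{-20}$. On a disc of radius $n^4\sqrt T$, the law of $\xi$ is within $o(1)$, in total variation, of that of the model run for time $T$ from independent opinions with means $P_{T'}\zeta$.

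$(b)$ Let $n^{0.05}\le J\le Cn^{0.55}$, $J'=J+\lceil\sqrt J\log^2n\rceil$, $T=s_J$ and $T'=s_{J'}$. Let $\xi'$ be the model run for time $T$ from independent opinions with arbitrary means $u'$. There is a coupling such that, with probability $1-o(1)$, $\xi'(x)\le\xi(x)$ at every $x$ in the window for which $u'\le P_{T'}\zeta-1/n$ on $B(x,n^3\sqrt T)$.
\end{proposition}

The proofs are postponed to the appendices.

\section{Proof of Theorem~\ref{th:window} (Critical window)}\label{s:window}

In this section $n=\frac12\log t$. We let $w=w(t)$ be either a constant in $(0,\pi/2)$, or $n^{-\alpha}$ with $0<\alpha\le0.45$. Consider the hypothesis
\begin{equation}\tag{$H_w$}
\P_{\sin w}\big[\xi_t\in\Circ^+(x,\sqrt t\log^2t)\big]\ge1-\eta_0/2\quad\text{for all large $t$ and all $x$.}
\end{equation}
The inductive step is the following.

\begin{proposition}\label{p:step}
Assume $(H_w)$, and let $A=w/\theta$ and $J=\lceil A^{1.1}\rceil$. For every $\eta>0$ there is $C$ such that $\P_m[\xi_t\in\Circ^+(x,\sqrt t)]\ge1-\eta$ for $m=\theta(C+3Jn^{-0.09})$, all large $t$ and all $x$.
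\end{proposition}

\begin{proof}[Proof of the first part of Theorem~\ref{th:window}]
We first check $(H_w)$ for some constant $w$. Run the model with $k$ independent uniform initial colours, and take a self-dual rectangle. Let $p$ be the probability that the sites of one given colour, drawn as $+$ edges, cross it horizontally. By symmetry, $p$ is also the probability that they cross it vertically when drawn as $-$ edges. Both events occur with probability at least $p^2$, and this cannot happen for two colours at once. Hence $p\le k^{-1/2}$. Now declare one colour to be $-$ and the others $+$. For $k$ large, RSW gives $(H_w)$ with $\sin w=1-2/k$.

Next assume $(H_w)$. Given $t$, apply Proposition~\ref{p:step} at time $L^2=t\log^4t$, and condition on the configuration $\zeta$ at time $L^2-t-T'$, where $T'=tn^{-20}$. Apply Proposition~\ref{p:gauss}$(a)$ on a grid of $n^C$ points, and use $|\nabla P_{T'}\zeta|\le C/\sqrt{T'}$. With probability $1-o(1)$ we get $P_{T'}\zeta\le m+C\theta\log n$ in the window. Since $Jn^{-0.09}\le CAn^{-0.04}$, Proposition~\ref{p:dual}$(a)$ and monotonicity give the hypothesis with $\alpha$ increased by $0.03$, a constant $w$ counting as $\alpha=0$.

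After fifteen steps $\alpha=0.45$. Then $Jn^{-0.09}\to0$, and Proposition~\ref{p:step} is the desired statement.
\end{proof}

The rest of the section proves Proposition~\ref{p:step}. Choose $L$ with $t=L^2+s_J$, take $J',T,T'$ as in Proposition~\ref{p:dual}$(b)$, and let $g=\min(w,\pi/2-w)/10$.

\medskip
\noindent\textbf{1) An auxiliary model.}

\medskip
\noindent In $G_{i+1}-G_i$, multiply the kernel by a smooth radial cut-off which equals one up to distance $(i+1)\sqrt{s_i}/2$ and vanishes beyond twice that distance. Call the result \emph{layer} $i$, and let $\tG_j$ be the sum of the layers $i<j$. The truncation errors have summable expected suprema, so $\max_j\sup|G_j-\tG_j|$ over the window has bounded mean.

Let $\psi(h)=\sin h$ for $|h|\le w+3g$, and $\psi(h)=\mathrm{sign}\,h$ otherwise. Let $\sigma^a$ be the voter model run for time $T$ from conditionally independent opinions with means $\psi(\theta(a+\tG_{J'}))$. We construct it from coalescing walks and one uniform variable per site, which we call the \emph{bottom noise}. It is positively associated, has the lattice symmetries, and is self-dual when $a=0$. So RSW applies to it, and this remains true if some layers are omitted. We stop each walk when it has moved a distance $n\sqrt T$. This changes the configuration in the window with probability at most $e^{-cn^2}$.

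Let $v_j=U(s_j,s_jn^{-20},\cdot)$. We apply Proposition~\ref{p:gauss}$(a)$ and Gaussian tail bounds on grids of $e^{CJ}$ points. With probability $1-O(e^{-10J})$,
\begin{equation}\label{cont}
|u_j(x)-u_k(y)|+|u_j(x)-v_j(y)|+\theta|\tG_j(x)-\tG_k(y)|\le C\theta\sqrt{J(k-j+\log n)}
\end{equation}
for all $j\le k\le J'$ and all $x,y$ in the window with $|x-y|\le n^{10}\sqrt{s_j}$. The right side is $o(g)$ whenever $k-j\le J'-J$.

\begin{lemma}\label{l:arm}
For $2\le j\le J/2$ and all $a,x$, a wall of $\sigma^a$ joins $B(x,2^{-j}L)$ to $\partial B(x,2^{-j/2}L)$ with probability at most $Ce^{-cj/\log j}$.
\end{lemma}

\begin{proof}
Consider the rings $A(x,r_k)$ with $r_k=2^{-j/2}j^{-10k}L$ and $k\le cj/\log j$. For ring $k$, call layer $i$ coarse if $\sqrt{s_i}\ge j^3r_k$. Let $Z_k$ be $a$ plus the sum of the coarse layers at $x$. Except with probability $Ce^{-cj^2}$, the gradient of each layer $i\le j$ is at most $j/\sqrt{s_i}$ on $B(x,\sqrt{s_i})$. In that case the coarse sum oscillates by less than $1$ on $B(x,r_k)$.

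Let $E_k^\pm$ be the event $\Circ^\pm(x,r_k)$ for the model built from the remaining layers with $a=0$. By RSW it has probability at least $c$. By monotonicity, no wall crosses ring $k$ if $Z_k\ge1$ and $E_k^+$ occurs, or if $Z_k\le-1$ and $E_k^-$ occurs.

Let $\mathcal G_k$ be generated by the white noise of the layers with $\sqrt{s_i}\ge j^4r_k$ and by all the noise located outside $B(x,j^5r_k)$. Given $\mathcal G_k$, the variable $Z_k$ is Gaussian with variance at least $c$. The events $E_k^\pm$ are independent of $(\mathcal G_k,Z_k)$, and $Z_k$ and $E_k^\pm$ are $\mathcal G_{k+1}$-measurable. So each ring blocks the wall with conditional probability at least $c$.
\end{proof}

\medskip
\noindent\textbf{2) A sharp threshold for the auxiliary model.}

\begin{lemma}\label{l:aux}
For every $\eta>0$ there is $a\ge0$ such that $\P[\sigma^a\in\Circ^+(x,\sqrt t)]\ge1-\eta$ for all large $t$ and all $x$.
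\end{lemma}

The combination of OSSS with Gaussian isoperimetry, and its use on many scales at once, follow \cite{DM23,Mui22}. The additional point here is the treatment of the bottom noise.

\begin{proof}
Take a square of side $L/100$, aligned with the percolation lattice. Let $F$ indicate that one of its $+$ regions touches all four sides, and let $\mathsf p(a)=\E F$. By RSW and association, $\mathsf p(0)\ge c$. We shall prove that
\begin{equation}\label{logistic}
\mathsf p(1-\mathsf p)\le C\mathsf p'+o(1).
\end{equation}
Integrating this and applying RSW gives the lemma.

The function $F$ is increasing in finitely many values of $\tG_{J'}$, and these form a nondegenerate Gaussian vector. Hence $f\mapsto\partial_f\E F$ is a positive linear functional, with $\partial_1\E F=\mathsf p'$. Our independent variables are the white noise of layer $i$ in squares of side $\sqrt{s_i}$, and the bottom noise in squares of side $n\sqrt T$.

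\emph{The algorithm.} Choose a uniform point of the square. Reveal the opinions on the horizontal and vertical lines through it, and follow every wall which meets this cross until it closes up or leaves the square. An unexplored piece of wall lies in one quadrant. It is either a loop or an arc which cuts off a set disjoint from the cross. If that set touches a side of the square, then so does the arc. So the unexplored walls have no effect on which sides are touched by the regions that meet the cross, and the algorithm determines $F$.

By Lemma~\ref{l:arm}, a variable of layer $i$ is revealed with probability at most $\delta_{\min(i,J)}$, where $\delta_i=Ce^{-ci/\log(i+2)}$. A bottom variable is revealed with probability at most $\delta_J$.

\emph{Gaussian variables.} Fix one of them, and let $f(y)$ be the standard deviation of its contribution to $\tG_{J'}(y)$. Let $\varpi$ be the conditional mean of $F$ given all the other variables. A shift of this white noise of norm $s$ moves the field by at most $sf$. By monotonicity and the Gaussian isoperimetric inequality, adding $sf$ to the field therefore raises $\varpi$ by at least $(c+o(1))s\varpi(1-\varpi)$ as $s\to0$. So the influence of the variable is at most $C\partial_f\E F$. The functions $f$ of layer $i$ add up to at most $C(i+1)^2$. Hence the Gaussian variables contribute at most $C\mathsf p'$ to the OSSS bound.

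\emph{Bottom variables.} Let $Q$ be a bottom square and $Q'$ the concentric square ten times larger. Suppose that \eqref{cont} holds for $\tG$, and that resampling the noise in $Q$ changes $F$ from $0$ to $1$. Then $\theta(a+\tG_{J'})\ge-(w+3g)$ somewhere in $Q'$, since otherwise all the opinions concerned would be $-$ both before and after. Hence $\theta(a+\tG_{J'})\ge-(w+4g)$ throughout $Q'$. Adding to the field any nonnegative function which exceeds $3A$ on $Q'$ turns all these opinions to $+$, and so makes $F=1$.

Such a function $f_Q$ is obtained as follows. Take the sum of the layers $i\in[J_1-A,J_1]$, where $J_1=J-10\log n$. Its variance is of order $A$. Let $f_Q$ be a large constant times its covariance with its value at the centre of $Q$. The Cameron--Martin norm of $f_Q$ is at most $C\sqrt A$. Its support has radius at most $2^An^C\sqrt T$, so $\sum_Qf_Q\le e^{CA}$. By \eqref{shift} with $z=C\sqrt J$,
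\[
\sum_Q\mathrm{Inf}_Q\le e^{C\sqrt{AJ}}\,\mathsf p'+o(1).
\]
Since $\sqrt{AJ}=o(J/\log J)$, multiplying by $\delta_J$ completes the proof of \eqref{logistic}.
\end{proof}

\medskip
\noindent\textbf{3) Long paths avoid extreme densities.}

\medskip
\noindent Fix $a$ as in Lemma~\ref{l:aux}, and let the initial mean of the voter model be $m=o(w)$. We claim that, with probability $1-o(1)$, for all $j\le J$ and all $x$ in the window:
\begin{align}
&\text{if $u_j(x)\ge\sin(w+g)$, then $x$ is on no $-$ path of $\xi_t$ of diameter $L/10$;}\label{pure1}\\
&\text{if $\theta(a+\tG_j(x))\le-(w+5g)$, then $x$ is on no $+$ path of $\sigma^a$ of diameter $L/10$.}\label{pure2}
\end{align}
By \eqref{cont}, either condition forces $j\ge100\log n$.

For \eqref{pure1}, condition on $\xi_{L^2-s_j}$. Let $t'=s_j+T-s_jn^{-20}$ and $\ell=\sqrt{t'}\log^2t'$. By \eqref{cont}, $v_j\ge\sin w$ on $B(x,3n\ell)$. For $y\in B(x,2n\ell)$, consider the event that $\xi_t\in\Circ^+(y,\ell)$ and that the dual walks from this ring move less than $\ell$ before they reach time $L^2-s_j$. By Proposition~\ref{p:dual}$(a)$ and $(H_w)$ it has probability at least $1-\eta_0$. Here we use that $w(t')=(1+o(1))w(t)$, a difference which is absorbed in $g$. These events have range of dependence at most $10\ell$. The Peierls bound, summed over $e^{CJ}$ positions and scales, gives \eqref{pure1}.

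For \eqref{pure2}, let $\ell=n^2\sqrt{s_j}$. The field $\tG_{J'}-\tG_j$ has range of dependence at most $\ell$ and variance at most $CJ$. By RSW, the sites where it is negative contain a $-$ circuit in $A(y,\ell)$ with probability at least $c$. By Gaussian isoperimetry, the sites where it is at most $C\sqrt J$ contain one with probability at least $1-\eta_0$. By \eqref{cont}, $\sigma^a=-1$ at all such sites in $B(x,3n\ell)$. The Peierls bound applies again.

\medskip
\noindent\textbf{4) Comparison with the voter model.}

\medskip
\noindent Choose $C_\eta$ so that $|G_j-\tG_j|\le C_\eta-1$ for all $j$, throughout the window, with probability at least $1-\eta$. Let $m=\sin(\theta(a+C_\eta+3Jn^{-0.09}))$. Use the coupling of Proposition~\ref{p:gauss}$(b)$ with $J'$ scales, followed by that of Proposition~\ref{p:dual}$(b)$ with $\zeta=\xi_{L^2-T'}$ and $\xi'=\sigma^a$.

Suppose that all the estimates above hold, that $\sigma^a$ has a $+$ circuit in the ring, and that a $-$ path of $\xi_t$ crosses the ring. The two paths meet at a site $x$. By \eqref{pure1}, \eqref{pure2} and \eqref{cont}, for $|y-x|\le n^3\sqrt T$ and all $j\le J'$,
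\[
u_j(y)\le\sin(w+2g),\qquad\theta(a+\tG_j(y))\ge-(w+6g).
\]
By induction on $j$, Proposition~\ref{p:gauss}$(b)$ applies at $y$. It gives $\arcsin u_j(y)\ge\theta(a+\tG_j(y)+1)$, and hence $|u_j(y)|\le\sin(w+6g)$. Taking $j=J'$, we obtain
\[
\psi\big(\theta(a+\tG_{J'}(y))\big)\le u_{J'}(y)-1/n .
\]
Therefore $\sigma^a(x)\le\xi_t(x)$, a contradiction. So $\xi_t$ has a $+$ circuit with probability at least $1-2\eta-o(1)$, and Proposition~\ref{p:step} is proved.\qed

\section{The configuration as a local function of the field}\label{s:local}

From now on $n=\log L$, and space is rescaled by $L$.

\subsection{The local rule}

Let $\e=n^{-0.01}$, $T=\e^2L^2$ and $T'=Tn^{-20}$. Let $k_L$ be the kernel $q_{T'/L^2}$, smoothly cut off at distance $\e$. Run coalescing walks for time $T$, stopping each one if it moves a rescaled distance $\sqrt\e$, and let $Y^x$ be their rescaled endpoints. Let $\mathsf U_y$ be independent and uniform on $[-1,1]$. We call the arrows which drive the walks, together with the $\mathsf U_y$, the \emph{noise}. For a distribution $\phi$, define
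\[
\sigma[\phi](x)=+1\quad\text{if and only if}\quad\mathsf U_{Y^x}\le\theta\,(k_L*\phi)(Y^x).
\]
This rule is increasing in $\phi$. The opinion at $x$ depends only on $\phi$ and the noise within distance $2\sqrt\e\to0$ of $x$. In law, the rule commutes with lattice translations and with changing the signs of both $\phi$ and $\sigma$.

\begin{proposition}\label{p:rule}
Fix $r\in(0,1]$ and a bounded set. Uniformly for bounded $a$, the model under $\P_{\theta a}$ can be coupled with $\Phi^r$ and an independent noise so that $\xi_{r^2L^2}=\sigma[\Phi^r+a]$ on this set with probability $1-o(1)$. Moreover $\theta^{-1}\sigma[\Phi]\to\Phi$ in probability.
\end{proposition}

\begin{proof}
We first check that no walk is stopped. By the density bounds, the expected number of relevant walks at time $2^{-i}T$ is at most $Cn2^i/\e^2$. So, with probability $1-o(1)$, none of them moves more than $(i+\log n)\sqrt{2^{-i}T}$ lattice steps before time $2^{1-i}T$, for any $i$ with $2^{-i}T\ge n^3$. None moves more than $n^4$ steps before time $2n^3$. The total rescaled displacement is thus $O(\e\log n)$.

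Apply Proposition~\ref{p:gauss}$(b)$ with $r^2L^2-T$ in place of $L^2$ and with $s_J=T'$, so that $J=O(\log n)$. Then apply Proposition~\ref{p:dual}$(a)$. Up to an error $o(1)$ in total variation, the ancestors receive independent opinions with means
\[
\theta\big(a+q_{T'/L^2}*\Phi^{r'}+O(n^{-0.08})\big),\qquad r'^2=r^2-(T+T')/L^2 .
\]
There are $O(n/\e^2)$ ancestors on average. Removing the error term and truncating the kernel therefore costs $O(n^{-0.16}/\e^2)=o(1)$ in squared Hellinger distance. The field $\Phi^r$ is $\Phi^{r'}$ plus an independent smooth field which tends to zero, so their laws on a bounded set are close in total variation. This proves the first claim.

Given $\Phi$, the integral of $\theta^{-1}\sigma[\Phi]$ against a test function has a mean which converges to the integral of $\Phi$. Covariances of opinions are bounded by a constant times meeting probabilities. The sum of these over one site is the expected range of a planar walk, which is $O(T/n)$. So the conditional variance is $O(\e^2)$.
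\end{proof}

The laws of $\Phi$ and $\Phi+a$ are equivalent on bounded sets. Proposition~\ref{p:rule}, together with RSW at $a=0$, therefore proves the second part of Theorem~\ref{th:window}.

\subsection{Good scales}

From here on, $L\to\infty$ before any other parameter is varied, and all bounds on probabilities are meant for large $L$. By Theorem~\ref{th:window}, Proposition~\ref{p:rule} and equivalence of laws, for every $\eta>0$ there is $C$ such that
\begin{equation}\label{circ}
\P\big[\sigma[\phi^{B(x,r)}\pm C]\in\Circ^\pm(x,r)\big]\ge1-\eta\qquad\text{for all $x$ and all $r\le1$.}
\end{equation}
Covering the ring with small rings, we can also ensure the following, for a constant $C=C(\eta,\delta)$ and with probability at least $1-\eta$:
\begin{equation}\label{force}
\text{$\sigma[\phi^{B(x,r)}\pm C]$ has no $\mp$ path of diameter $\delta r$ in $A(x,r)$.}
\end{equation}
The constants do not depend on $r$, and so the estimates below are uniform under rescaling.

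\begin{lemma}\label{l:good}
For every $b>0$ there is $\eta_b>0$ with the following property. Let $E(x,r)$ be events determined by the field and the noise in $\{r/8<|y-x|<3r/4\}$. Suppose that $E(x,r)$ has probability at least $1-\eta_b$ for the field $\phi^{B(x,r)}+a$, for all $x$, $r\le1$ and $a\in\R$. Let $\phi$ be a GFF and $K$ a compact subset of its domain. Then, with probability tending to one as $k\to\infty$, for every $x\in K\cap2^{-k}\Z^2$ the event $E(x,2^{-i})$ holds for all but $bk$ of the $i\in[k/2,k]$. This is uniform under the addition of constants to $\phi$.
\end{lemma}

\begin{proof}
By equivalence of laws we may take a whole-plane GFF. Call $i$ regular if the harmonic extension of the field into $B(x,2^{-i})$ oscillates by at most $C$ on $B(x,\frac{15}{16}2^{-i})$. For $C=C(b)$ large, all but $bk/2$ indices are regular, except with probability $O(e^{-10k})$ \cite[Proposition 4.3]{MQ20}.

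Condition on the field and the noise outside $B(x,2^{-i})$. If $i$ is regular, then $E(x,2^{-i})$ fails with conditional probability at most $C'\sqrt{\eta_b}$, by the Cameron--Martin formula and the Cauchy--Schwarz inequality. The event is determined by the data outside $B(x,2^{-i-3})$. A binomial bound in each residue class modulo $3$ and a union bound over $x$ finish the proof.
\end{proof}

Write $\phi_r(x)$ for the circle average. By \eqref{circ}, Lemma~\ref{l:good} applies, for $C_0=C_0(b)$ large, to the event
\[
E_0(x,r)=\big\{\sigma[\phi-\phi_{r/2}(x)\pm C_0]\in\Circ^\pm(x,r)\text{ for both signs}\big\}.
\]
On $E_0(x,r)$, if $\pm\phi_{r/2}(x)\ge C_0$ then $\sigma[\phi]\in\Circ^\pm(x,r)$. Consequently, if a wall of $\sigma[\phi]$ crosses the ring, then $|\phi_{r/2}(x)|<C_0$ and $\sigma[\phi\pm2C_0]\in\Circ^\pm(x,r)$.

\subsection{Walls rarely approach each other}

Call a component of the intersection of a wall with a disc a \emph{chord} if its ends lie on the boundary circle. Let $\cN(x;r,R)$ be the number of chords of $B(x,R)$ which meet $B(x,r)$. This is half the number of crossings of the annulus by walls.

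\begin{proposition}\label{p:arms}
Consider $\sigma[\phi^B+a]$, where $B$ is the unit disc. The following hold uniformly in $a$ and under rescaling, for discs contained in a fixed compact subset of $B$.

$(a)$ For fixed $r<R$, the variables $\cN(x;r,R)$ are tight.

$(b)$ For fixed $d>0$, with probability tending to one as $\rho\to0$, the set $\{y:\cN(y;\rho,d)\ge2\}$ can be covered by $\rho^{-1/4}$ discs of radius $\rho$.
\end{proposition}

\begin{proof}
We count clusters, in the spirit of Aizenman, Kesten \& Newman \cite{AKN87}. Let $\rho=2^{-k}$. For $y\in\rho\Z^2\cap B(0,0.3)$, let $\cN_y$ be the number of chords of $B(0,1/2)$ which meet $B(y,\rho)$. Let $\cN_{\rm out}=\cN(0;0.45,0.5)$. We claim that, with probability tending to one as $k\to\infty$,
\begin{equation}\label{akn}
\sum_y(\cN_y-1)_+\le\rho^{-1/8}(\cN_{\rm out}+1).
\end{equation}

Condition on the noise and on the field outside $B(0,0.4)$. Let $\mathcal K^\pm$ be the number of $\pm$ regions of $B(0,1/2)$ which contain a crossing of $\{0.45<|y|<0.5\}$. Then $\mathcal K^\pm\le\cN_{\rm out}+1$. The function $\mathcal K^+$ is decreasing in the field, and $\mathcal K^-$ is increasing.

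By Lemma~\ref{l:good} we may assume that for each $y$ the event $E_0(y,2^{-i})$ holds for some $i\in[0.99k,k-3]$. Let $f_{y,i}$ be a standard bump, equal to $2C_0$ on $B(y,0.6\cdot2^{-i})$ and supported in $B(y,2^{-i})$. If $\cN_y\ge1$, then adding $\pm f_{y,i}$ creates a $\pm$ circuit. This circuit merges all the $\pm$ regions which join $B(y,\rho)$ to $\partial B(0,1/2)$. The $\cN_y$ chords border at least $\cN_y+1$ such regions, so
\[
\cN_y-1\le\mathcal K^+(\phi)-\mathcal K^+(\phi+f_{y,i})+\mathcal K^-(\phi)-\mathcal K^-(\phi-f_{y,i}).
\]
The bumps have bounded norm, and we may assume that their Gaussian coordinates are all at most $C\sqrt k$ in absolute value. Moreover $\sum_{y,i}f_{y,i}\le C\rho^{-0.02}\chi$ for a fixed $\chi\in C_c^\infty(B(0,0.4))$. By Cauchy--Schwarz, $|\partial_\chi\E\mathcal K^\pm|\le C(\cN_{\rm out}+1)$. Now \eqref{shift} and Markov's inequality give \eqref{akn}.

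Each chord which meets $B(0,1/4)$ is counted in at least $c/\rho$ of the $\cN_y$. So \eqref{akn} implies
\begin{equation}\label{contract}
\cN(0;1/4,1/2)\le C\rho^{7/8}(\cN_{\rm out}+1)+C/\rho .
\end{equation}

To use this, return for a moment to the unscaled voter model. Fix a small $\eta_1>0$. Let $Q(\ell)$ be the least integer such that, at time $\ell^2$, $\P_m[\cN(x;\ell/4,\ell/2)>Q(\ell)]\le\eta_1$ for all $x$ and $m$. Let $Q^*=\max_{1\le\ell\le L}Q(\ell)$. If $\eta_1$ is small enough, the events $\{\cN(x;r/4,r/2)\le Q^*\}$ satisfy the hypothesis of Lemma~\ref{l:good} with $b=1/4$. For large $|a|$ this follows from \eqref{circ}, and for bounded $a$ from Proposition~\ref{p:rule} and equivalence of laws.

Take any fixed annulus, and cover its middle circle by the inner discs of finitely many rings for which these events hold. Every crossing of the annulus crosses one of the rings. Hence $\cN(x;r,R)/(Q^*+1)$ is tight.

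Suppose that $Q$ is unbounded. Let $L\to\infty$ along a sequence with $Q(L)=Q^*\to\infty$. By \eqref{contract} with $\rho$ small, $\cN(0;1/4,1/2)\le Q^*/2$ with probability arbitrarily close to one. This transfers to the voter model at time $L^2$ for bounded $|m|/\theta$, by Proposition~\ref{p:rule}. For large $|m|/\theta$, Theorem~\ref{th:window} shows that the count is zero with probability at least $1-\eta_1$. Both statements are uniform in the centre, so they contradict the definition of $Q(L)$.

Thus $Q$ is bounded, which proves $(a)$. Part $(b)$ follows from $(a)$ and \eqref{akn}, applied in finitely many discs of diameter less than $d$.
\end{proof}

\section{Convergence of a chordal interface}\label{s:chordal}

Let $D$ and $\phi$ be as in Section~\ref{ss:arcs}. To simplify the notation we take $D$ to be the unit disc. In $\sigma[\phi]$, replace the opinions outside $B(0,1-\delta_L)$ by $+$ in the upper half-plane and by $-$ in the lower half-plane. Let $\gamma_L$ be the resulting wall from $\mathsf a$ to $\mathsf b$, with its ends moved by $O(1/L)$.

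\begin{theorem}\label{th:chordal}
If $M$ is large and $\delta_L\to0$ slowly enough, there are initial segments of $\gamma_L$ which converge in probability to $\Gamma(\phi)$.
\end{theorem}

We use local sets as in \cite{SS13}: given a local set, the field is a zero-boundary GFF in the complement plus its conditional mean, which is harmonic there.

\subsection{Tightness and bounded boundary values}

\begin{lemma}\label{l:shield}
There is an absolute constant $C_1$ with the following property. Let $\cA$ be a local set determined by $\phi$, with $\cA\cup\partial D$ connected, whose conditional mean is a bounded function. Let $K\subset\cA\cap D$ be a compact set, determined by $\cA$ and this function, near which the function is at least $C_1$. Then, with probability tending to one as $k\to\infty$, every point of $K$ is surrounded by a $+$ circuit which stays at distance between $2^{-k}$ and $2^{-k/2}$ from it. The same holds with the signs reversed.
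\end{lemma}

\begin{proof}
Let $x\in2^{-k}\Z^2$ be within $2^{-k}$ of $K$. Given $\cA$, the averages $\phi_{2^{-i-1}}(x)$, $k/2\le i\le k-3$, are Gaussian with means at least $C_1$. By Beurling's estimate their covariances lie in $[0,C2^{-|i-j|/2}]$. So the sum over any set of indices has variance at most $Ck$. For $C_1$ large, half of the averages exceed $C_0$, except with probability $e^{-10k}$. Take a union bound over $x$, and apply Lemma~\ref{l:good} to $E_0$.
\end{proof}

Fix $M\ge C_1+2\lambda$. The level line $\Gamma^+$ of $\phi$ at height $M$ is an $\SLE_4(-1;2M/\lambda-1)$ \cite{WW17}. It is simple and avoids the lower arc. It meets the upper arc in a closed set of zero length which accumulates at $\mathsf a$ and $\mathsf b$. The boundary values along it are $M\pm\lambda$, so Lemma~\ref{l:shield} applies.

Choose $\delta_L\to0$ so slowly that, with probability tending to one, every point of $\Gamma^+\cap B(0,1-\delta_L)$ is surrounded by a $+$ circuit of diameter at most $\delta_L$. Then a $-$ path from the lower arc cannot cross any fixed excursion of $\Gamma^+$ from the upper arc. Do the same for the level line $\Gamma^-$ at height $-M$. Every Hausdorff limit of $\gamma_L$ then lies in the closed region between $\Gamma^-$ and $\Gamma^+$, which meets $\partial D$ in a set of zero length.

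It follows that a sub-arc of $\gamma_L$ of diameter $\delta$ contains a piece of macroscopic diameter at a macroscopic distance from $\partial D$. By Proposition~\ref{p:arms}$(a)$, the maximal number of disjoint sub-arcs of diameter $\delta$ is tight. Hence $\gamma_L$ is tight as a curve \cite{AB99}.

Pass to a subsequence and a Skorokhod representation in which $(\phi,\gamma_L)$ converges to $(\phi,\gamma)$. We include in the convergence the side of $\gamma_L$ on which each rational point lies, and the closures of the sets in Proposition~\ref{p:arms}$(b)$ for dyadic $\rho$ and $d$. Let $\cS$ be the union over $d$ of the intersection over $\rho$ of the limiting sets. It has Hausdorff dimension at most $1/4$, and it contains every double point of $\gamma$ in $D$.

In particular $\gamma$ never retraces an arc. We may therefore parametrise all our curves by the strictly increasing continuous clock $\sum_j2^{-j}(|z_j-\mathsf a|-\dist(z_j,\gamma[0,t]))$, where $(z_j)$ is dense in $D$.

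If $\gamma_L[0,t]$ stays at a fixed positive distance from an open set, then it is a function of the noise and of the field outside that set. This passes to the limit, so the sets $\gamma[0,t]$ are local \cite[Sections 3 and 4.3]{SS13}. Let $h_t$ be the conditional mean of $\phi$ at time $t$, and $h$ its conditional mean given the whole local set $\gamma$.

\begin{lemma}\label{l:bounded}
The $h_t$ and $h$ are functions, bounded by a deterministic constant.
\end{lemma}

\begin{proof}
Consider the nested $\mathrm{CLE}_4$ determined by the zero-boundary part of $\phi$, in which the label changes by $\pm2\lambda$ from one generation to the next. Stop it when the label reaches $\pm C_2$, where $C_2\ge C_1+M+2\lambda$ is a multiple of $2\lambda$. The result is a local set $\cA$, determined by $\phi$, whose conditional mean is a function bounded by $C_2+M$ \cite{ASW19}.

If $\gamma$ entered the interior of a stopped loop, it would meet the carpet of the next generation there. Lemma~\ref{l:shield}, applied to that generation, excludes this. So $\gamma\subset\cA$, and the union of $\cA$ with $\gamma[0,t]$ is $\cA$. Since a union of conditionally independent local sets is local \cite{SS13}, $h_t$ and $h$ are conditional expectations of the bounded function attached to $\cA$.
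\end{proof}

\subsection{The height gap}

Let $X$ be an independent Brownian motion started from a rational point $z\in D$. On the event that it hits $\gamma$ before $\partial D$, the bounded martingale $h(X_s)$ has a limit $b(X)$ at the hitting time.

This limit can be read from the field. Let $y_i$ be points of the path before the hitting time, chosen as functions of $(\gamma,X)$, with $\dist(y_i,\gamma)\in[2^{-i},2^{1-i}]$. Given $(\gamma,h,X)$, the variables $\phi_{2^{-i-1}}(y_i)-h(y_i)$ are centred and Gaussian. By Beurling's estimate their covariances are at most $C2^{-|i-j|/2}$. Therefore
\begin{equation}\label{cesaro}
\frac1p\sum_{i=j+1}^{j+p}\phi_{2^{-i-1}}(y_i)\longrightarrow b(X)\quad\text{in probability, as $j\to\infty$ and then $p\to\infty$.}
\end{equation}

\begin{proposition}\label{p:gap}
There is a deterministic $\beta$ such that, almost surely, $b(X)=\beta$ if $z$ is on the $+$ side, and $b(X)=-\beta$ if $z$ is on the $-$ side.
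\end{proposition}

The idea of changing a path by a Cameron--Martin shift at a good scale is familiar from the study of Liouville metrics \cite{MQ20,GM21}.

\begin{proof}
Fix $\eta>0$. We work with $\gamma_L$. Let $\tau_i$ be the first time that $X$ is within $2^{-i}$ of $\gamma_L$. For a large $k$, put $r=2^{-k}$ and $y=X_{\tau_k}$. We restrict throughout to the event that $z$ is on the $-$ side and that $X[0,\tau_k]\subset B(0,1-\eta)$. The constants in Steps 1 and 2 depend on a small $\eta'>0$, chosen in Step~4, but not on $k$ or $p$.

\medskip
\noindent\textbf{1) Typical scales.} We claim that there is $K$, and for each $\delta>0$ a constant $C(\delta)$, such that each of the following fails with probability at most $\eta'$, for all but a small fraction of the $k\in[k_1/2,k_1]$, when $k_1$ is large.
\begin{itemize}
\item[(T1)] $\cN(y;2r,Kr)\le1$.
\item[(T2)] $\sigma[\phi\pm C(\delta)]$ has no $\mp$ path of diameter $\delta r$ in $B(y,3Kr)$.
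\item[(T3)] $|(\phi,f)_\nabla|\le C\|f(r\,\cdot)\|_{C^4}$ for all smooth $f$ supported in $B(y,3Kr)$.
\end{itemize}
Let $x$ be the point of $2^{-k_1}\Z^2$ nearest to $X_{\tau_{k_1}}$. By Beurling's estimate, $2^i|x-X_{\tau_i}|$ is tight. If $b$ in Lemma~\ref{l:good} is small, any prescribed finite number of consecutive rings around $x$ are all good, for most positions of this block of scales.

For (T1), let $\delta'$ be small and $R=\delta'Kr$. Consider the time at which $X$ first comes within $R$ of $\gamma_L$. Except with probability $C\sqrt{\delta'}$, it then stays in a disc of radius $R/(10\delta')$ until it hits $\gamma_L$. Apply Lemma~\ref{l:good} to the events of Proposition~\ref{p:arms}$(b)$, for the rings around $x$ with radii between $\delta'R$ and $R/\delta'$. This is possible once $K$ is large, because the number of these rings does not depend on $K$. With high probability, the points of the disc at which (T1) fails can then be covered by one disc of radius $\delta'R$ and $C_{\delta'}K^{1/4}$ discs of radius $2r$. The existence of such a cover does not depend on the future of $X$. By the Markov property and Beurling's estimate, $y$ falls in the cover with probability at most $C\sqrt{\delta'}+C_{\delta'}K^{-1/4}$.

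For (T2), apply Lemma~\ref{l:good} to $E_0$ and to the event \eqref{force} for the field minus its circle average. These averages are bounded by $C_0$, because $\gamma_L$ crosses the rings around $x$.

For (T3), let $Z_i$ be the $H^{-2}$ norm, modulo constants, of the field in $B(x,2^{-i})$ rescaled to the unit disc. By the Poincar\'e inequality in $L^1$, for a smooth function $f$ this norm is at most $C\sum_{j\ge i}2^{i-j}\|\nabla f\|_{L^2(A(x,2^{1-j}))}$. So $(\sum_iZ_i^2)^{1/2}$ is $C$-Lipschitz in the Cameron--Martin norm. By Gaussian concentration, $\sum_{k_1/4\le i\le k_1}Z_i^2\le Ck_1$ for all grid points $x$ simultaneously, with probability tending to one. Hence $Z_i$ is bounded for most $i$, which gives (T3).

\medskip
\noindent\textbf{2) The graft.} In Steps 2 and 3, lengths are in units of $r$. Let $x'$ be a point of $\gamma_L$ nearest to $y$. Round the midpoint of $x'$ and $y$ to a point $o$ of a fixed grid of black lattice vertices, of mesh about $0.01$. We use $o$ as the origin. Let
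\[
\Lambda=B(y,0.9)\cup\big\{\text{points within $0.1$ of }X[0,\tau_k]\cap B(y,K+1)\big\}.
\]
This set lies on the $-$ side, at distance at least $0.1$ from $\gamma_L$. Put $C'=C(0.001)$. Choose a smooth function $f_0$ as follows.
\begin{itemize}
\item On $B(o,1/4)$ it is a fixed radial function, equal to $C'$ on $B(o,0.03)$ and to $-C'$ outside $B(o,0.05)$.
\item Elsewhere it is nonpositive, equals $-C'$ on $\Lambda$, and vanishes at distance more than $0.05$ from $\Lambda$.
\end{itemize}
On (T2), the configuration $\sigma[\phi+f_0]$ has a $+$ island around $o$. Every $+$ region of diameter at least $0.002$ which meets $B(o,0.2)$ lies in $B(o,0.06)$.

By the \emph{reference law} we mean the law obtained by replacing $\phi$ by $\phi^{B(o,1/4)}$ in this disc. Under it, consider the $+$ regions of $\sigma[\phi+f_0]$ inside $B(o,0.06)$ which meet both $\{\im>0.005\}$ and $\{\im<0.003\}$. Their number is tight, by Proposition~\ref{p:arms}$(a)$. So for small $\delta$ there is a deterministic height $s\in(0,0.002)$ for which the following holds with probability as close to one as we wish.
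\begin{itemize}
\item[(T4)] None of these regions has its lowest point within $30\delta$ of height $s$.
\end{itemize}
Let $\cL$ be the union of those which reach below height $s-30\delta$.

The \emph{stem} is the following arc. It runs straight from $x'$ towards $o$ until it meets $\partial B(o,0.2)$. It follows this circle the short way to height $s$. It then runs horizontally through the island, and ends $0.1$ beyond $o$. Obtain $f$ from $f_0$ by adding a nonnegative function, supported within $20\delta$ of the stem, so that $f\ge C(\delta)$ within $10\delta$ of the stem. By discretising, we may take $f$ from a family whose size and $C^4$ norms are bounded, given $o$.

Assume (T1), (T4), and (T2) for both $0.001$ and $\delta$. Let $\gamma'$ be the chordal wall of $\sigma[\phi+f]$. It has three properties.

\emph{First, $\gamma'=\gamma_L$ outside $B(y,K)$.} The field is lowered only on the $-$ side and away from $\gamma_L$, so the $+$ region attached to the upper arc can only grow. The field is raised only inside $B(y,2)$. By (T1), the annulus between $B(y,2)$ and $\partial B(y,K)$ is crossed by exactly one old region of each sign. So nothing outside $B(y,K)$ is newly attached to the upper arc, or cut off from the lower arc.

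\emph{Second, $X[0,\tau_k]$ stays on the $-$ side of $\gamma'$, at distance at least $0.05$ from it.} This path is at distance at least $1$ from $x'$, whereas the stem lies in $B(x',0.75)$. Near the rest of the path in $B(y,K+1)$, the lowered field leaves no $+$ path of diameter $0.001$.

\emph{Third, in $B(o,0.15)\cap\{\im>0.005\}$ the $+$ region attached to the upper arc coincides with $\cL$.} By (T2) there is a $+$ path along the stem. It is joined to the $+$ side of $\gamma_L$ at $x'$, and it meets every region in $\cL$. Conversely, any attached point of this set is joined to the $20\delta$-neighbourhood of the stem by a $+$ path of $\sigma[\phi+f_0]$. By (T4) it belongs to $\cL$.

\medskip
\noindent\textbf{3) Leading the Brownian motion onto the graft.} Let $V^+$ be the average of $\phi_{2^{-i-1}}(X_{\tau_i})$ over $k+p<i\le k+2p$. Let $V^-(o)$ be the analogous average over $k-2p<i\le k-p$, with the stopping times defined by the distance to $\gamma_L\cup B(o,2K)$. (The radii $2^{-i}$ are in the original units.) By the first property, $V^-(o)$ is unchanged when $\phi$ is replaced by $\phi+f$.

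Let $Z=B(o,0.12)\cap\{\im>0.01\}$, and let $o'$ be the point at distance $0.1$ above $o$. Start a Brownian motion uniformly on $\partial B(o',0.01)$, and condition it to hit $\cL$ before it leaves $Z$. On the events of Step~2 this condition has probability at least $c$. Indeed, any loop in $Z$ around the disc of radius $0.005$ centred $0.02$ above $o$ meets $\cL$. Define $V^*$ like $V^+$, using this motion, the set $\cL$ and the field $\phi+f_0$. Let $\mu$ be a median of $V^*$ given the field and the noise, with $\mu=0$ if this is undefined.

The variable $\mu$ depends only on the field and the noise in $B(o,0.2)$. Let $\beta^*$ be a median of $\mu$ under the reference law. This number depends on $k,p,L$ and our constants, but not on $o$ or $z$.

With probability at least $c$, the path of $X$ after $\tau_k$ reaches $B(o',0.001)$ inside $B(y,0.85)$, keeping a distance $0.01$ from the stem and from $B(o,0.06)$. Its exit distribution from $B(o',0.01)$ is then at least a constant times the uniform one. So, by the second and third properties, with conditional probability at least $c$ the variable $V^+$ for the field $\phi+f$ is at most $\mu$. The same holds with ``at least $\mu$''.

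\medskip
\noindent\textbf{4) Conclusion.} Let $\mathcal B$ be the event that $X[0,\tau_{k+2p}]\subset B(0,1-\eta/2)$ and that $|V^-(o)-V^+|>\eta$ for some grid point $o$ within $r$ of $X_{\tau_{k+2p}}$. There are boundedly many such points. For fixed $k$ and $p$, the variables involved converge as $L\to\infty$ to their analogues for $\gamma$. By \eqref{cesaro}, $\P[\mathcal B]$ is as small as we wish if $p$ is large and then $k$ is large.

Condition on $\gamma_L$, on $X[0,\tau_k]$, and on the field and the noise outside $B(o,r/4)$. This determines $V^-(o)$. Inside the disc the noise is fresh, and the field is $\phi^{B(o,r/4)}$ plus a harmonic function. In the limit $L\to\infty$, this function is $h$ plus a Gaussian harmonic function of bounded variance on $B(o,0.23r)$. By Lemma~\ref{l:bounded}, it is bounded on $B(o,0.22r)$ by a constant depending only on $\eta$, except with probability $\eta$.

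When this bound holds, the conditional law in $B(o,0.2r)$ is uniformly equivalent to the reference law. So $\mu\le\beta^*$ with conditional probability at least some $c_1(\eta)>0$. Take $\eta'=c_1\eta$ in Step~1, and take $\delta$ so small that (T4) fails with conditional probability at most $\eta'$. Combining this with Step~3, we obtain
\[
c_1\big(\P[V^-(o)>\beta^*+\eta]-\eta\big)-5\eta'
\le C\,\P\big[\text{(T3) holds, and $\mathcal B$ holds at $o$ for $\phi+f$}\big]\le C\,\P[\mathcal B].
\]
For the last inequality, sum over the values of $(o,f)$ and apply the Cameron--Martin formula. The density is bounded on (T3). After the change of variables, each outcome is counted a bounded number of times.

The constants do not depend on $p$ or $k$. Choose $p$ large, and then a large typical $k$, passing to a subsequence in $L$ if necessary. Together with the symmetric bound, this gives $\P[|V^-(o)-\beta^*|>\eta]\le14\eta$. By \eqref{cesaro}, $b(X)$ is within $3\eta$ of a deterministic number, except with probability $15\eta$. Since $\eta$ is arbitrary, $b(X)$ is deterministic on the $-$ side.

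The same $k$, $p$ and constants can be used for two starting points and for both sides. A change of sign, combined with a unit lattice translation, exchanges the two reference experiments and turns $\beta^*$ into $-\beta^*$. So the constant does not depend on $z$, and it changes sign with the side.
\end{proof}

\subsection{Identifying the limit}

\begin{proof}[Proof of Theorem~\ref{th:chordal}]
Fix $t$, and run $X$ until it hits $\gamma[0,t]\cup\partial D$. By Beurling's estimate, a set of dimension less than $1/2$ has zero harmonic measure. So if $X$ ends in $D$, it ends neither in $\cS$ nor at $\gamma(t)$. Only one strand of $\gamma_L$ then passes near its endpoint, and $\gamma[0,t]$ coincides with $\gamma$ there. Formula \eqref{cesaro} also holds for the local set $\gamma[0,t]$. Applying Proposition~\ref{p:gap} to a final portion of $X$, we see that $h_t$ has boundary value $\beta$ on the left of $\gamma[0,t]$ and $-\beta$ on its right. It has the values $\pm M$ almost everywhere on $\partial D$. Being bounded, it is determined by these values.

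Map $D$ to the upper half-plane, with $\mathsf a\mapsto0$ and $\mathsf b\mapsto\infty$, and work before $\gamma$ reaches $\mathsf b$. For $\gamma_L$, let $g_t$ be the Loewner map, $\mathsf T_t$ the capacity time and $\mathsf W_t$ the driving function. Let $\mathsf V_t^-\le\mathsf W_t\le\mathsf V_t^+$ be the images of $0^\pm$. These functions of $t$ are equicontinuous, by Beurling's estimate, so we may assume that they converge too. In the limit, $\pm\mathsf V^\pm$ are increasing and $(\mathsf V^\pm-\mathsf W)\,\dd\mathsf V^\pm=2\,\dd\mathsf T$. The boundary values give, for large $z$,
\[
\pi(h_t(z)+M)=(M-\beta)\sum_\pm\arg(g_t(z)-\mathsf V^\pm_t)+2\beta\arg(g_t(z)-\mathsf W_t).
\]

The process $h_t(z)$ is a martingale. Its covariation with $h_t(z')$ is the decrease of the Green function, whose differential is
\[
\im\frac2{g_t(z)-\mathsf W_t}\ \im\frac2{g_t(z')-\mathsf W_t}\ \dd\mathsf T_t .
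\]
Expanding at infinity, we find that
\begin{align*}
N_1&=(M-\beta)(\mathsf V^++\mathsf V^-)+2\beta\mathsf W,\\
N_2&=(M-\beta)\big((\mathsf V^+)^2+(\mathsf V^-)^2\big)+2\beta\mathsf W^2-8M\mathsf T
\end{align*}
are continuous local martingales, and that $\langle N_1\rangle=16\lambda^2\mathsf T$. In particular $\beta\ne0$, since otherwise $N_1$ would have finite variation. So $\mathsf W$ is a semimartingale with $\langle\mathsf W\rangle=4\lambda^2\mathsf T/\beta^2$. It\^o's formula gives
\[
\dd N_2=2\mathsf W\,\dd N_1+8(\lambda^2/\beta-\beta)\,\dd\mathsf T,
\]
and so $\beta=\pm\lambda$. In capacity time there is thus a standard Brownian motion $\mathsf B$ with
\[
\mathsf W=2\mathsf B-\frac{M-\beta}{2\beta}(\mathsf V^++\mathsf V^-).
\]

Suppose that $\beta=-\lambda$, and put $c_2=(M+\lambda)/(2\lambda)>1$. Then
\[
\mathsf V^+-\mathsf W=-2\mathsf B-(c_2-1)\mathsf V^+-c_2\mathsf V^- .
\]
Almost every time satisfies $\mathsf V^-<\mathsf W<\mathsf V^+$. Starting from such a time, a fast enough increase of $\mathsf B$ keeps $\mathsf W-\mathsf V^-$ bounded below and makes $\mathsf V^+-\mathsf W$ negative. This has positive probability, which is impossible.

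Hence $\beta=\lambda$. Near zero, each gap $|\mathsf V^\pm-\mathsf W|$ behaves like a Bessel process of dimension $2+\varrho/2$, so it does not return to zero. We have obtained the equations of $\SLE_4(\varrho;\varrho)$, whose solution is unique in law \cite{MS16}. Its trace is simple, and it reaches $\mathsf b$ only at infinite capacity. Since $\gamma$ retraces no arc, it equals this trace until it reaches $\mathsf b$.

The boundary values are $\pm\lambda$, so this curve is $\Gamma(\phi)$. Every subsequential limit is thus the same function of $\phi$, and the convergence holds in probability.
\end{proof}

\section{Proof of Theorem~\ref{th:main} (Domain walls)}\label{s:final}

Let $t=L^2$. By Proposition~\ref{p:rule}, applied on slowly growing sets, it suffices to consider $\sigma[\Phi]$. On compact subsets of $U$ this equals $\sigma[\widehat\Phi]$. By equivalence of laws, Theorem~\ref{th:chordal} applies to $\widehat\Phi+f$ for every $f\in\mathcal F$. Write $\gamma_L^f$ for the corresponding chordal wall.

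By Proposition~\ref{p:arms}$(a)$, the set of wall arcs in a compact subset of $U$ is tight, as a compact set of curves. Take a subsequential limit, jointly with $\cS$ and with the countably many curves and circuit events used below. It is enough to show that every level arc is a limiting wall arc, and that every nonconstant limiting wall arc is a limit of level arcs.

The first statement is immediate. A level arc is a limit of sub-arcs of some $\gamma^f_L$. These stay away from the support of $f$, so they are wall arcs of $\sigma[\Phi]$.

For the second, choose a disc $U'$ containing $K$, with closure in $U$, such that almost surely $\partial U'\cap\cS=\emptyset$. Almost every radius will do, since $\dim\cS<1$. Extend the given arc along its wall until it closes up or reaches $\partial U'$ at both ends. The limit $\omega$ of the extended arc is either a closed curve or a chord with distinct ends.

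If $\omega$ is a chord, let $x_+$ and $x_-$ be its ends. If it is closed, let them be two distinct points of its outer boundary which are not in $\cS$. In both cases $\omega$ visits each of $x_\pm$ only once. Take small discs around $x_\pm$. Join them, by disjoint corridors which avoid $\omega$, to small excursions of $\Gamma^\pm$ from the upper and lower arcs.

Let $f=f_+-f_-$, where $f_\pm\in\mathcal F_+$ is large on the corresponding disc and corridor, and is supported close to them. By \eqref{force}, for large enough amplitudes $\sigma[\widehat\Phi+f]$ has a $\pm$ circuit around $x_\pm$, joined to a $\pm$ path along the corridor. By Lemma~\ref{l:shield} and monotonicity, these paths are joined to the upper and lower arcs respectively.

Consider any point of the wall outside small neighbourhoods of $x_\pm$. Its $+$ side is now connected to the upper arc, and its $-$ side to the lower arc, by paths which stay away from $\mathsf a$ and $\mathsf b$. So $\gamma^f_L$ passes through this point before it approaches $\mathsf b$. By Theorem~\ref{th:chordal}, what remains of $\omega$ consists of one sub-arc, or two disjoint sub-arcs, of $\Gamma(\widehat\Phi+f)$. They avoid the support of $f$, so they are level arcs.

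Shrinking the discs shows that $\omega$ is simple. If it is closed, we may therefore choose $x_\pm$ as close as we like to one end of the given arc. In both cases the given arc is a limit of level arcs.\qed

\appendix

\section{Gaussian approximation of the density}\label{app:gauss}

In this appendix we prove Proposition~\ref{p:gauss}. Let $\Delta$ be the generator of the walk, and let $\mathsf c(x)=-\xi(x)\Delta\xi(x)/2$ be the flip rate at $x$. Then $\dd\xi(x)=\Delta\xi(x)\,\dd t+\dd\mathsf M(x)$. The $\mathsf M(x)$ are martingales with no common jumps, and $\dd\langle\mathsf M(x)\rangle=4\mathsf c(x)\,\dd t$. We use the Bernstein inequality for martingales repeatedly. In every application the jumps are so small that it gives a Gaussian tail.

\begin{lemma}\label{l:rate}
Let $Q$ be a square of side $\ell\in[Le^{-n^{0.57}},L]$, let $I$ be a time interval of length comparable to $\ell^2$, and let $S=\ell^2n^{-8}$. Write $\mathrm{Av}$ for the average over $Q\times I$. For any initial state, with probability at least $1-e^{-n}$,
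\[
\mathrm{Av}(4\mathsf c)=\frac\pi n\Big(1-\mathrm{Av}(\xi\,P_S\xi)+O(n^{-0.4})\Big).
\]
\end{lemma}

\begin{proof}
Let $\mathsf g=\int_0^Sp_s\,\dd s$. Then $\Delta\mathsf g=p_S-\delta_0$, $\|\mathsf g\|_1=S$, $\|\nabla\mathsf g\|_1\le C\sqrt S$ and $\mathsf g(0)=\pi^{-1}\log S+O(1)$. Let $\chi$ approximate $\mathbf 1_Q$ from above or from below, varying smoothly on the scale $\ell/n$. The generator maps $V=\sum\chi\,\xi\,(\mathsf g*\xi)$ to
\[
4\mathsf g(0)\sum\chi\mathsf c-2\sum\chi(1-\xi P_S\xi)+\sum\xi\big[\Delta(\chi\,\mathsf g*\xi)-\chi\Delta(\mathsf g*\xi)\big].
\]
The last sum is $O(\ell^2n^{-3})$, and $|V|\le C\ell^2S$. The martingale part of $V$ has jumps $O(S)$, and its bracket over $I$ is $O(S^2\ell^4)$. So, except with probability $e^{-n^2}$, the integral over $I$ of the first two terms is $O(\ell^4n^{-2})$. The result follows by using both choices of $\chi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:gauss}$(a)$]
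Condition on the configuration at time $L^2-s''$, where $s''=\min(n^{30}s',L^2)$. If $s''<L^2$, the conditional means of $U(s,S,y)$ and $u(s',x)$ differ by $O(n^{-5})$, by the smoothness of the heat kernel. If $s''=L^2$, then Hoeffding's inequality shows that both are within $n^{-5}$ of $m$, except with probability $e^{-n}$.

The difference between $U(s,S,y)$ and its conditional mean is the final value of a martingale with bracket
\[
\int_0^{s''-s}\sum_{y'}p_{S+v}(y-y')^2\,4\mathsf c_{L^2-s-v}(y')\,\dd v .
\]
Apply Lemma~\ref{l:rate} to cells of side $\sqrt S$ and duration of order $S$, using only $|\xi P_S\xi|\le1$. There are $e^{O(n^{0.56})}$ cells that matter. Except with probability $e^{-n/2}$, the bracket is at most $C\theta^2\log(ns'/s)$. The same bound holds for $u(s',x)$, and Bernstein's inequality concludes the proof. It also bounds the running maxima of these martingales.
\end{proof}

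\begin{proof}[Proof of Proposition~\ref{p:gauss}$(b)$]
Cut each range $(s_{j+1},s_j]$ of the variable $s$ into $n^4$ equal intervals. For these intervals, cut space into squares of side $\lfloor\sqrt{s_j}/n^2\rfloor$. A \emph{cell} $\alpha$ is the product of a square and an interval. Write $|\alpha|$ for its volume, $x_\alpha$ for its centre and $s_\alpha$ for its largest value of $s$, and let $\bar u_\alpha=u(s_\alpha,x_\alpha)$. Only the cells within $n\sqrt{s_\alpha}$ of the window matter.

Let $\Lambda_\alpha^\pm$ be the integrated rates of upward and downward flips in $\alpha$. Their difference is a boundary term and is negligible. Apply part $(a)$ with $z=n^{0.3}$, and then Markov's inequality. This shows that $P_S\xi=\bar u_\alpha+O(n^{-0.19})$ on all but a fraction $1/n$ of the cell, where $S$ is as in Lemma~\ref{l:rate}. Also $\mathrm{Av}(\xi)=\mathrm{Av}(P_S\xi)+O(n^{-4})$. Hence, except with probability $e^{-cn^{0.6}}$, all the cells satisfy
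\begin{equation}\label{rates}
\Lambda^\pm_\alpha=\lambda_\alpha+O(|\alpha|n^{-1.19}),\qquad\text{where}\quad\lambda_\alpha=\frac{\pi|\alpha|}{8n}\max(1-\bar u_\alpha^2,1/n).
\end{equation}

\emph{The coupling.} Count the flips of each sign in $\alpha$ until their compensator reaches $\lambda_\alpha$. If it has not done so by the end of the interval, complete the count with an auxiliary Poisson process. Call the results $\Pi_\alpha^\pm$. These counting processes have no common jumps. By the time-change theorem for such processes, given the past at the start of an interval, the $\Pi_\alpha^\pm$ for that interval are independent Poisson variables with means $\lambda_\alpha$.

Apply a randomised quantile transform to $(\Pi^+_\alpha-\Pi^-_\alpha)/\sqrt{2\lambda_\alpha}$. This gives independent standard normal variables $Z_\alpha$. Since $\lambda_\alpha\ge e^n$, the Berry--Esseen theorem shows that the transform changes the value by at most $e^{-n/3}$ whenever $|Z_\alpha|\le n^{0.4}$. Let $W$ be a white noise with $W(\alpha)=\sqrt{|\alpha|}Z_\alpha$.

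\emph{The error.} Fix $x$. As $s$ decreases, $u(s,x)$ is a martingale with increments $\sum_yp_s(x-y)\,\dd\mathsf M(y)$. Its bracket over one interval is $O(n^{-4})$. So it moves by at most $1/n$ in each interval, except with probability $e^{-cn^2}$. Stop it at the end of the first interval in which $|u|$ exceeds $1-\kappa/2$.

By It\^o's formula, the change in $\arcsin u$ is $\int(1-u^2)^{-1/2}\dd u$ plus a term bounded by a constant times the quadratic variation. By \eqref{rates}, that term is $O(\theta^2J)$. On each cell, replace the integrand against $\dd\mathsf M$ by the constant
\[
t_\alpha=(1-u(s_\alpha,x)^2)^{-1/2}\,q_{s_\alpha}(x-x_\alpha).
\]
The error is a martingale with bracket $O(Jn^{-2})$. It is $O(\sqrt Jn^{-0.69})$, except with probability $e^{-cn^{0.6}}$.

It remains to compare $\sum_\alpha t_\alpha\mathsf M(\alpha)$ with $\theta G_j(x)$. Apart from the Berry--Esseen errors, the difference is the sum of three martingales.
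\begin{itemize}
\item The first is $\sum_\alpha t_\alpha(\mathsf M(\alpha)-2\Pi_\alpha^++2\Pi_\alpha^-)$. Its bracket is $4\sum_{\alpha,\pm}t_\alpha^2|\Lambda_\alpha^\pm-\lambda_\alpha|$, which is $O(\theta^2Jn^{-0.19})$ by \eqref{rates}.
\item The second is $\sum_\alpha\big(t_\alpha\sqrt{8\lambda_\alpha}-\theta\sqrt{\pi|\alpha|}\,q_{s_\alpha}(x-x_\alpha)\big)Z_\alpha$. Part $(a)$ gives $|\bar u_\alpha-u(s_\alpha,x)|\le n^{-0.19}$ for $|x-x_\alpha|\le n\sqrt{s_\alpha}$, so its bracket is $O(\theta^2Jn^{-0.38})$.
\item The third is the error made by discretising the kernel in $\theta G_j$. Its bracket is $O(\theta^2Jn^{-4})$.
\end{itemize}
Their sum exceeds $\theta Jn^{-0.09}/2$ with probability at most $Ce^{-cJn^{0.01}}+e^{-cn^{0.6}}$.

Take a union bound over a grid of mesh $\sqrt{s_J}/n^2$. The estimate extends to all $x$, because $|\nabla u_j|\le C/\sqrt{s_j}$ and, with probability $1-o(1)$, $|\nabla G_j|\le n/\sqrt{s_j}$. Finally, suppose that $|u_i(x)|\le1-\kappa$ for all $i<j$. By the maximal form of part $(a)$, the martingale at the nearest grid point has then not been stopped before $s_j$.
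\end{proof}

\section{Estimates for the coalescing walks}\label{app:dual}

\begin{proof}[Proof of Proposition~\ref{p:dual}]
Run the dual walks for time $T$, and continue the survivors independently for a further time $T'$. Reading $\zeta$ at their endpoints gives them independent opinions with means $P_{T'}\zeta$. This agrees with the true dual unless two of them meet during the last $T'$ units of time. For two walks whose positions are given at time $T-T''$, the local limit theorem bounds the probability of such a meeting by $CT'/T''$.

$(a)$ Take $T''=T/2$. By the density bounds, the expected number of pairs of relevant walks at that time is $O(n^{18})$. So the total error is $O(n^{-2})$.

$(b)$ Take $T''=Te^{-\sqrt J}$, and use the same walks for $\xi$ and $\xi'$ until time $T-T''$. Link two surviving walks if they are within $3n\sqrt{T''}$ of each other, and call the connected components \emph{groups}. By the density bounds, the expected number of connected sets of $k$ relevant walks is at most $e^{CJ}(Cn^3e^{-\sqrt J})^{k-1}$. So, with probability $1-o(1)$, every group has at most $k=C\sqrt J$ members. With probability $1-o(1)$, no walk moves more than $n\sqrt{T''}$ in the remaining time. We may therefore treat the groups as independent.

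Consider a group such that $u'\le P_{T'}\zeta-1/n$ within $n\sqrt T$ of its members. Let $\nu$ be the true law of its vector of opinions. Let $\nu_1$ and $\nu_2$ be the laws obtained when the walks stop at time $T$ and receive independent opinions with means $P_{T'}\zeta$ and $u'$ respectively. By the first paragraph,
\[
\|\nu-\nu_1\|_{\rm TV}\le Ck^2T'/T''=o\big((2n)^{-k}\big).
\]
Couple $\nu_1$ and $\nu_2$ through the same walks and the same uniform variables. The coupling is monotone, except with probability $ke^{-cn^2}$. With probability at least $\frac12(2n)^{-k}$, all the opinions are $+$ under $\nu_1$ and all are $-$ under $\nu_2$. Therefore
\[
\nu_1(E)-\nu_2(E)\ge\tfrac13(2n)^{-k}
\]
for every increasing event $E$ which is neither empty nor certain. It follows that $\nu$ stochastically dominates $\nu_2$. Coupling these two laws monotonically in each such group proves the claim.
\end{proof}

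\begin{thebibliography}{99}
\bibitem{AB99} Aizenman, M. and Burchard, A.: H\"older regularity and dimension bounds for random curves. \emph{Duke Math. J.} \textbf{99}, (1999).
\bibitem{AKN87} Aizenman, M., Kesten, H. and Newman, C. M.: Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.} \textbf{111}, (1987).
\bibitem{ASW19} Aru, J., Sep\'ulveda, A. and Werner, W.: On bounded-type thin local sets of the two-dimensional Gaussian free field. \emph{J. Inst. Math. Jussieu} \textbf{18}, (2019).
\bibitem{Bef08} Beffara, V.: The dimension of the SLE curves. \emph{Ann. Probab.} \textbf{36}, (2008).
\bibitem{BK02} van den Berg, J. and Kesten, H.: Randomly coalescing random walk in dimension $\ge3$. In \emph{In and Out of Equilibrium}, Progr. Probab. \textbf{51}, Birkh\"auser, 2002.
\bibitem{BG80} Bramson, M. and Griffeath, D.: Asymptotics for interacting particle systems on $\Z^d$. \emph{Z. Wahrsch. verw. Gebiete} \textbf{53}, (1980).
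\bibitem{CS73} Clifford, P. and Sudbury, A.: A model for spatial conflict. \emph{Biometrika} \textbf{60}, (1973).
\bibitem{CG86} Cox, J. T. and Griffeath, D.: Diffusive clustering in the two dimensional voter model. \emph{Ann. Probab.} \textbf{14}, (1986).
\bibitem{DM23} Dewan, V. and Muirhead, S.: Upper bounds on the one-arm exponent for dependent percolation models. \emph{Probab. Theory Relat. Fields} \textbf{185}, (2023).
\bibitem{GP24} Godr\`eche, C. and Picco, M.: Interfaces of the two-dimensional voter model in the context of SLE. arXiv:2405.20885.
\bibitem{GM21} Gwynne, E. and Miller, J.: Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} \textbf{223}, (2021).
\bibitem{HL75} Holley, R. and Liggett, T. M.: Ergodic theorems for weakly interacting infinite systems and the voter model. \emph{Ann. Probab.} \textbf{3}, (1975).
\bibitem{HMN15} Holmes, M., Mohylevskyy, Y. and Newman, C. M.: The voter model chordal interface in two dimensions. \emph{J. Stat. Phys.} \textbf{159}, (2015). arXiv:1409.0136.
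\bibitem{KT23} K\"ohler-Schindler, L. and Tassion, V.: Crossing probabilities for planar percolation. \emph{Duke Math. J.} \textbf{172}, (2023).
\bibitem{Lig85} Liggett, T. M.: Interacting Particle Systems. \emph{Springer}, 1985.
\bibitem{Mil10} Miller, J.: Universality for SLE(4). Preprint, 2010.
\bibitem{MQ20} Miller, J. and Qian, W.: The geodesics in Liouville quantum gravity are not Schramm--Loewner evolutions. \emph{Probab. Theory Relat. Fields} \textbf{177}, (2020).
\bibitem{MS16} Miller, J. and Sheffield, S.: Imaginary geometry I: interacting SLEs. \emph{Probab. Theory Relat. Fields} \textbf{164}, (2016).
\bibitem{Mui22} Muirhead, S.: The sharp phase transition for smooth percolation of strongly correlated Gaussian fields. Preprint, 2022.
\bibitem{OSSS05} O'Donnell, R., Saks, M., Schramm, O. and Servedio, R.: Every decision tree has an influential variable. \emph{Proc. 46th IEEE FOCS}, 2005.
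\bibitem{Pit82} Pitt, L. D.: Positively correlated normal variables are associated. \emph{Ann. Probab.} \textbf{10}, (1982).
\bibitem{SS09} Schramm, O. and Sheffield, S.: Contour lines of the two-dimensional discrete Gaussian free field. \emph{Acta Math.} \textbf{202}, (2009).
\bibitem{SS13} Schramm, O. and Sheffield, S.: A contour line of the continuum Gaussian free field. \emph{Probab. Theory Relat. Fields} \textbf{157}, (2013).
\bibitem{TCP15} Tartaglia, A., Cugliandolo, L. F. and Picco, M.: Percolation and coarsening in the bidimensional voter model. arXiv:1506.05321.
\bibitem{TCP18} Tartaglia, A., Cugliandolo, L. F. and Picco, M.: Coarsening and percolation in the kinetic $2d$ Ising model with spin exchange updates and the voter model. arXiv:1805.05775.
\bibitem{WW17} Wang, M. and Wu, H.: Level lines of Gaussian free field I: zero-boundary GFF. \emph{Stochastic Process. Appl.} \textbf{127}, (2017).
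\end{thebibliography}

\end{document}
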